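\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sb}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Lay}{\mathcal L}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Emin}{E_{\min}}
\newcommand{\Etop}{E_{\mathrm{top}}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\Od}{Od}

\begin{document}

\title{On time-periodic solutions and the failure of nonlinear Landau damping near BGK waves}
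\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear one-dimensional Vlasov--Poisson system near a space-periodic Bernstein--Greene--Kruskal (BGK) wave, with uniform or non-uniform ion background. We prove that every smooth, positive, symmetric one-well wave is a limit in $W^{s,p}$, $1\le p<\infty$, $s<1+\frac1p$, of exact time-periodic solutions which have the same ion background and are not travelling waves. No smallness or monotonicity is assumed. Nonlinear Landau damping therefore fails in these topologies near every such wave, including those around which the linearised flow is known to damp.

The solutions are Lipschitz superpositions of a Cantor family of KAM contours. The main difficulty comes from the trapped electrons. Each trapped contour creates a moving singularity of the field at its turning point, and the resulting field is too rough for the usual KAM theorems. We straighten all turning points at once, use position as the evolution variable, and control the small divisors in the self-consistent response by averaging over the contours.
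\end{abstract}

\tableofcontents

\section{Introduction}

The electrons of a one-dimensional collisionless plasma, moving against ions at rest with density $\rho_+$, are described by the Vlasov--Poisson system
\begin{align}
&\pa_tf+v\pa_xf+G\pa_vf=0,\qquad (x,v)\in\T\times\R,\label{E:V}\\
&G=\pa_x\varphi,\qquad \pa_{xx}\varphi=\int f\,dv-\rho_+(x).\label{E:P}
\end{align}
We take $\T=\R/2\mathbb Z$; any other period reduces to this one by scaling. The space-inhomogeneous steady states are the BGK waves~\cite{BGK}.

Much is now known about the linearised dynamics. BGK waves are often unstable to perturbations of longer period~\cite{GS,Lin}. For perturbations of the same period, Guo and Lin~\cite{GL} constructed spectrally stable waves, and Despr\'es~\cite{De} proved linear Landau damping around Boltzmannian states. Had\v zi\'c and Moreno~\cite{HM} excluded embedded eigenvalues for a large class of waves of small period, and deduced time-averaged damping for the monotone ones. More recently, Weder~\cite{We} developed a scattering theory for the linearised two-species system, and Bian, Grenier, Huang and Pausader~\cite{BGHP} determined the linear stability of generic small waves with uniform background.

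The question behind these works is whether the damping survives in the nonlinear system. Near homogeneous equilibria the answer depends on the topology. Damping holds for Gevrey perturbations~\cite{MV,BMM}, whereas Lin and Zeng~\cite{LZ} showed that it fails in $W^{s,p}$ for $s<1+\frac1p$. Their counterexamples are travelling waves, which are found by solving an ordinary differential equation. This route is closed near a BGK wave. If $\rho_+$ is not constant there is no Galilean invariance. If it is constant, a travelling wave is a boosted steady state and does not contradict damping modulo symmetries. A counterexample has to be truly time-dependent, and then its characteristics form a periodically forced pendulum, with resonances in every energy range. In this paper we construct such counterexamples.

\subsection{Steady states}

We consider steady states of \eqref{E:V}--\eqref{E:P} of the form
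\begin{equation}\label{E:STEADY}
f_0(x,v)=\mu(E(x,v)),\qquad E(x,v)=\tfrac12v^2-\varphi_0(x),
\end{equation}
under the following assumptions.
\begin{enumerate}
\item[$(\mu)$] ({\em Profile}) $\mu\in C^\infty(\R)$ is positive, and $|\mu^{(j)}(E)|\le CE^{-2}$ for $E\ge1$ and $0\le j\le3$.
\item[$(\varphi)$] ({\em One symmetric well}) $\rho_+\in C^\infty(\T)$ and $\varphi_0\in C^2(\T)$ are even, $\varphi_0(0)=0$, $\varphi_0'>0$ on $(0,1)$, and $\varphi_0''(0)>0>\varphi_0''(1)$.
\end{enumerate}
There are two main families of examples.

{\em Uniform background.} If $\rho_+$ is constant, then $\varphi_0$ solves an autonomous second order equation. Every nonconstant solution of minimal period $2$ therefore satisfies $(\varphi)$, after a translation and the addition of a constant. These are the classical BGK waves, of any amplitude.

{\em Prescribed potential.} In~\cite{De,HM} one chooses $\varphi_0$ and defines $\rho_+$ by the Poisson equation. Our assumptions cover the case where $\varphi_0$ is smooth and even, with profiles such as $\exp(-E)$ or $(1+E^{2k})^{-1}$. The small parameter of those papers can be absorbed into $\mu$.

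\subsection{Trapping and the period function}

The characteristic system $\dot x=v$, $\dot v=\varphi_0'(x)$ has a hyperbolic point $(0,0)$ at energy $0$ and an elliptic point $(1,0)$ at energy $\Emin=-\varphi_0(1)$. Particles with $\Emin<E<0$ are {\em trapped}, and those with $E>0$ are {\em passing}. We set
\[
\Pi(E)=\int_{x_E}^1\frac{dx}{\sqrt{2(E+\varphi_0(x))}},
\]
where $x_E\in(0,1)$ is the turning point, $\varphi_0(x_E)=-E$, if $E<0$, and $x_E=0$ if $E>0$. The period of the orbit is $4\Pi$ in the first case and $2\Pi$ in the second. Clearly $\Pi'<0$ on $(0,\infty)$. We make no assumption on the sign of $\Pi'$ in the trapped region.

\subsection{Main results}

\begin{theorem}[Time-periodic solutions near BGK waves]\label{T:MAIN}
Let $(f_0,\varphi_0)$ be a steady state of the form \eqref{E:STEADY} satisfying $(\mu)$ and $(\varphi)$. Let $1\le p<\infty$, $0\le s<1+\frac1p$ and $\eta>0$. Then for every sufficiently large $\Om$ the system \eqref{E:V}--\eqref{E:P}, with the same $\rho_+$, has a solution $(f,G)$ defined for all $t\in\R$ such that:
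\begin{enumerate}
\item[(a)] $f\ge0$ is Lipschitz in $(t,x,v)$ and compactly supported in $v$, and $G$ is $C^1$ and odd in $x$;
\item[(b)] $f$ is $\frac{2\pi}\Om$-periodic in $t$, and $\frac{2\pi}\Om$ is the minimal period of $G$;
\item[(c)] $\displaystyle\sup_{t\in\R}\Big(\|f(t)-f_0\|_{W^{s,p}(\T\times\R)}+\|(1+v^2)(f(t)-f_0)\|_{L^1(\T\times\R)}\Big)<\eta$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Failure of nonlinear Landau damping]\label{C:MAIN}
Let $f_0$, $s$, $p$ be as above. Every $W^{s,p}$-neighbourhood of $f_0$ contains a Lipschitz initial datum whose solution stays in that neighbourhood for all time, and whose field satisfies
\[
\inf_{G_\infty\in L^2(\T)}\ \lim_{t\to\infty}\frac1t\int_0^t\inf_{x_0\in\T}\|G(t',\cdot+x_0)-G_\infty\|_{L^2}\,dt'>0 .
\]
In particular the field does not converge, even in time average and modulo translations.
\end{corollary}

The admissible topologies include $H^s$ for $s<\frac32$ and, by Sobolev embedding, $C^{0,\alpha}$ for every $\alpha<1$. The corollary applies in particular to the waves of~\cite{De,HM,BGHP} which satisfy $(\mu)$ and $(\varphi)$, and for which the linearised field is known to decay.

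\begin{remark}[Scope]
The range $s<1+\frac1p$ is the one found in~\cite{LZ} for homogeneous equilibria. We do not prove that it is optimal for BGK waves, and we make no claim about smooth small perturbations. The lower bound on $\Om$ depends on $\eta$. Potentials which are not even, and profiles which depend on the sign of $v$, are not treated.
\end{remark}

{\em Related constructions.} Time-dependent superpositions of small BGK waves were proposed, as approximate solutions, by Buchanan and Dorning~\cite{BD}, and they appear as late-time states in simulations~\cite{BCP}. The closest rigorous work is that of Franzoi and Roulley~\cite{FR}. They construct quasi-periodic solutions for which $f$ is a multiple of the indicator function of a strip, close to a flat one. In that setting there are two contours and no turning points. In the positive direction, Faou, Rousset and Seetohul~\cite{FRS} study the large time nonlinear dynamics near inhomogeneous states of the Vlasov--HMF model, whose field is always smooth. We know of no earlier construction of undamped solutions near a given BGK wave, other than boosts of steady states.

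\subsection{Proof strategy}

We look for a solution of the form
\begin{equation}\label{E:ANSATZ}
f(t,x,v)=\int m(a)\,1_{\mathcal O_a(t)}(x,v)\,da,
\end{equation}
where the region $\mathcal O_a(t)$ is bounded by an invariant contour with label $a$. There are four obstacles.

{\em 1. Resonances.} Only contours with Diophantine frequency can be expected to persist. We therefore take $m$ supported on a Cantor set, so that $f$ is constant across all resonant gaps. The use of KAM curves to build non-smooth first integrals goes back to Lazutkin~\cite{La} and P\"oschel~\cite{Po}. Here the curves also have to generate the field in which they move.

{\em 2. Turning points.} A trapped contour contributes a square-root singularity to the density at its turning point. Since $m$ is only bounded, the density is in general no better than $C^{3/2}$, and its singularities move with the solution. We make the turning points $x=X(t,a)$ unknowns and use them as coordinate lines. In these coordinates everything is smooth in $t$, and one transversal derivative is enough. In the spirit of Kirchg\"assner's spatial dynamics~\cite{Ki}, we solve the nonlinear system exactly from $x=0$ to $x=1$. Only a matching condition at $x=1$ remains, and its linearisation loses derivatives in time alone.

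{\em 3. The self-consistent response.} The linearised equation for a single contour is solved with a Wronskian, as in KAM theory~\cite{Ze,LGJV}, and the good unknown in the sense of Alinhac~\cite{Al} is the variation of the field at fixed $x$. Amp\`ere's law gains one time derivative, which is less than the small divisors lose. However, the current is an integral over the labels, and after this integration the divisors cost only a logarithm. This is a form of velocity averaging~\cite{GLPS}. It shows that the response operator is of lower order (Proposition~\ref{P:KEY}).

{\em 4. Creating an oscillating mode.} Following an idea of~\cite{LZ}, we add a thin layer of particles next to a resonance. It is small in $W^{s,p}$ but changes the dispersion relation by an amount of order one. We then bifurcate as in~\cite{CR}, with Hamilton's Nash--Moser theorem~\cite{Ha} in place of the implicit function theorem.

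\medskip
{\bf Plan of the paper.} In Section~\ref{S:PREP} we reduce to waves with a convenient profile and estimate the small divisors. Section~\ref{S:CONT} introduces the adapted coordinates and computes the linearised contour equations. Section~\ref{S:EXIST} contains the main estimate and the proofs of Theorem~\ref{T:MAIN} and Corollary~\ref{C:MAIN}. The reduction is justified in Appendix~\ref{A:PREP}, and the results we use from~\cite{Ha} are stated in Appendix~\ref{A:TAME}.

\section{Prepared waves and small divisors}\label{S:PREP}

It is enough to consider $s=1+\beta$ with $0<\beta<\frac1p$. Fractional Sobolev spaces carry the Gagliardo norm.

\begin{proposition}\label{P:PREP}
Every wave satisfying $(\mu)$ and $(\varphi)$ is a limit, in the norm of Theorem~\ref{T:MAIN}(c), of steady states \eqref{E:STEADY} with the same $\rho_+$, with $\mu$ and $\varphi_0$ smooth, which satisfy $(\varphi)$ and the following two properties.
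\begin{enumerate}
\item[(P1)] For some $\Etop>2$ we have $\mu>0$ on $[\Emin,\Etop)$, $\mu=0$ on $[\Etop,\infty)$, and $\mu'\le0$ near $\Etop$.
\item[(P2)] There is a finite union $\mathcal I$ of disjoint compact intervals in $(\Emin,0)\cup(0,\infty)$ on which $\Pi'\ne0$, and whose interior contains $\operatorname{supp}\mu'\cap[\Emin,\infty)$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{A:PREP}. From now on $(f_0,\varphi_0)$ is such a {\em prepared} wave. We may assume that $\mathcal I\cap(0,\infty)$ is a single interval containing $[\frac12,2]$.

{\em Labels.} We label a trapped energy in $\mathcal I$ by its turning point $a\in A_1\subset(0,1)$, so that $E(a)=-\varphi_0(a)$. We label a passing energy in $\mathcal I$ by the speed $a\in A_2$ at $x=0$, so that $E(a)=a^2/2$. Let $A$ be the disjoint union of $A_1$ and $A_2$, let $A_*=(1,2)\subset A_2$, and put
\[
P(a)=\Pi(E(a)),\qquad m_0(a)=-\mu'(E(a))|E'(a)|.
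\]
Then $P$ is smooth with $P'\neq0$, $m_0$ is smooth and supported in the interior of $A$, and $f_0=\int_Am_0(a)1_{\{E<E(a)\}}\,da$.

The next lemma is the reason why no nondegeneracy assumption on the wave is needed.

\begin{lemma}\label{L:DENSE}
Let $\varphi\in C[0,1]$ be nonnegative and strictly increasing. Then the functions $x\mapsto\int\nu(a)\sqrt{a^2+2\varphi(x)}\,da$, $\nu\in C_c^\infty(A_*)$, are dense in $C[0,1]$.
\end{lemma}

\begin{proof}
If a measure $\varsigma$ annihilates them, then $\int\sqrt{a^2+2\varphi}\,d\varsigma=0$ for $a\in A_*$, and by analyticity for all $a>0$. Expanding for large $a$ gives $\int\varphi^k\,d\varsigma=0$ for all $k\ge0$. Since $\varphi$ is injective, $\varsigma=0$ by the Stone--Weierstrass theorem.
\end{proof}

Fix an integer $b$ with $(b+1)(1-\beta p)>2$. For $\Om\ge1$ and $0<\gamma<\frac12$ let
\[
\D_\gamma=\{a\in A:\ |\sin(n\Om P(a))|\ge\gamma n^{-b}\ \text{ for all }n\ge1\}.
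\]

\begin{lemma}\label{L:DIOPH}
With $C$ independent of $\Om$, $\gamma$ and $n$,
\begin{gather}
|A\setminus\D_\gamma|\le C\gamma,\qquad \|1_{A\setminus\D_\gamma}\|_{W^{\beta,p}(A)}^p\le C\Om^{\beta p}\gamma^{1-\beta p},\label{E:GAPS}\\
\int_{\D_\gamma}\frac{|u|\,da}{|\sin n\Om P|}\le C\log\frac{2n}\gamma\,\Big(\|u\|_{L^1(A)}+\frac1n\|u'\|_{L^1(A)}\Big).\label{E:AVG}
\end{gather}
\end{lemma}

\begin{proof}
Since $P'\ne0$, the $n$-th condition removes at most $Cn\Om$ intervals, each of length at most $C\gamma n^{-b-1}\Om^{-1}$. The $p$-th power of the $W^{\beta,p}$ norm of an indicator function is subadditive under unions, and for an interval $I$ it is at most $C|I|^{1-\beta p}$. Summing in $n$ gives \eqref{E:GAPS}.

For \eqref{E:AVG}, divide $A$ into intervals $I$ of length comparable to $(n\Om)^{-1}$. On each of them $\int_{I\cap\D_\gamma}|\sin n\Om P|^{-1}\le C|I|\log(2n/\gamma)$ and $\sup_I|u|\le|I|^{-1}\int_I|u|+\int_I|u'|$. Now sum over $I$.
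\end{proof}

\section{Invariant contours in adapted coordinates}\label{S:CONT}

We seek solutions with the symmetries
\[
f(t,x,v)=f(t,-x,-v)=f(-t,x,-v).
\]
By the first symmetry we may work on $0\le x\le1$, with specular reflection at the two {\em walls} $x=0$ and $x=1$. By the second, $G$ is even in time and we only need the branch of each contour which moves towards $x=1$.

Let $\Sb=\R/\frac{2\pi}{\Om}\mathbb Z$. For a Banach space $\mathfrak B$ we write $\X(\mathfrak B)=C^\infty(\Sb;\mathfrak B)$. The even part, odd part and mean of a function of time are denoted by $\Ev$, $\Od$ and $\av{\cdot}$. Smooth tame maps are understood in the sense of~\cite{Ha}.

\subsection{The shooting problem}

The {\em data} are $z=(h,\xi,c,m)$. Here $h(\tau,a)-\tau$ is an odd element and $\xi(t,a)$ an even element of $\X(C^1(A))$, $c\in\R$, and $m\in L^3(A)$. The contour with label $a$ consists of the orbits $x(t;\tau,a)$ of $\ddot x=G(t,x)$ which start at time $t=h(\tau,a)$ from
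\begin{equation}\label{E:START}
(x,\dot x)=\big(a+\xi(t,a),\ \xi_t(t,a)\big)\ \text{ if }a\in A_1,\qquad (x,\dot x)=\big(0,\ a+\xi(t,a)\big)\ \text{ if }a\in A_2 .
\end{equation}
The number $c$ is the strength of an artificial force $c\cos(\Om t)e(x)$, which will vanish in the end. The function $e\in C_c^\infty(0,1)$ is chosen in Section~\ref{S:CANTOR}.

Fix a bounded linear extension operator $\operatorname{ext}:C^1(A_1)\to C^1[0,1]$ whose images are supported in a fixed compact subset of $(0,1)$. We define a new coordinate $y\in[0,1]$ by
\[
x=X(t,y):=y+\operatorname{ext}\big(\xi(t,\cdot)|_{A_1}\big)(y),
\]
and write $\hat u(t,y)=u(t,X(t,y))$. The trapped contour $a$ now starts on the fixed line $y=a$. Let
\[
\begin{array}{llll}
y_a=a,& Y(\sigma,a)=a+(1-a)\sigma^2,& j=1&\text{ on }A_1,\\
y_a=0,& Y(\sigma,a)=\sigma,& j=0&\text{ on }A_2,
\end{array}
\]
for $(\sigma,a)\in\Sigma:=[0,1]\times A$, and let $A(y)=A_2\cup\{a\in A_1:a<y\}$. Denote by $T(\tau,\sigma,a)$ the time at which the orbit reaches $y=Y(\sigma,a)$, and by $W=\sigma^jw(\tau,\sigma,a)$ the relative velocity $\dot x-X_t=X_y\dot y$ at that time. Given a function $u(\tau,\sigma,a)$, we define $\bar u(t,y,a)$ by $\bar u(T,Y,a)=u$.

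Newton's law and Poisson's equation for the ansatz \eqref{E:ANSATZ} take the form
\begin{align}
T&=h(\tau,a)+\int_0^\sigma\frac{X_yY_\sigma}{W}\,d\sigma',\label{E:S1}\\
W^2&=W_0^2+2\int_0^\sigma\big[X_y(\hat G-X_{tt})-WX_{ty}\big]Y_\sigma\,d\sigma',\label{E:S2}\\
\hat G&=\int_0^y\big(\hat\rho-\rho_+(X)\big)X_y\,dy'+c\cos(\Om t)e(X),\qquad \hat\rho=2\Ev\int_{A(y)}m\bar W\,da .\label{E:S3}
\end{align}
In \eqref{E:S1}--\eqref{E:S2} the coefficients are evaluated at $(T,Y)$, with $W_0=0$ on $A_1$ and $W_0=a+\xi(h,a)$ on $A_2$. Conversely, differentiating in $\sigma$ shows that for any solution with $w>0$ the point $(x,v)=(X(T,Y),X_t(T,Y)+W)$ moves along the orbit starting from \eqref{E:START}. This branch of the contour is the graph $v=V(t,x,a)$, where $\hat V=X_t+\bar W$. The opposite branch is $v=-V(-t,x,a)$. Since $X_t$ is odd, this explains the formula for $\hat\rho$.

We call a solution {\em steady} if $h=\tau$, $c=0$, the functions $\xi$, $T-\tau$, $w$, $\hat G$ do not depend on time, and $X_y>0$, $w>0$. The prepared wave is a steady solution with $\xi=0$ and $m=m_0$.

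\begin{lemma}\label{L:SHOOT}
Near any steady solution, the system \eqref{E:S1}--\eqref{E:S3} has a unique nearby solution for all nearby data. The map
\[
z\mapsto(T-\tau,w,\hat G,\hat\rho)\in\X(C(\Sigma))^2\times\X(C^1[0,1])^2
\]
is smooth tame. The same holds within the class of steady solutions, where the spaces are Banach spaces and $\Om$ plays no role.
\end{lemma}

\begin{proof}
We solve \eqref{E:S2} for $w$. On $A_1$ this means dividing by $\sigma^2$, which produces the operator $u\mapsto\sigma^{-2}\int_0^\sigma\sigma'u\,d\sigma'$, bounded on $C(\Sigma)$. The system becomes $\mathbf U=\Phi(\mathbf U,z)$ for $\mathbf U=(T-\tau,w,\hat G)\in\X(C(\Sigma))^2\times\X(C[0,1])$. The map $\Phi$ is smooth tame, because all compositions involving the unknowns or the data, other than those with fixed smooth functions, act in the time variable only.

No derivative falls on $\delta\mathbf U$ in $D_{\mathbf U}\Phi\,\delta\mathbf U$. For instance, $\delta\bar W$ is obtained by applying the bar to $\delta W-W_\tau\delta T/T_\tau$. Fix $k\ge1$. Let $n_1(y)$ be the supremum of the $C^k(\Sb)$ norms of $\delta T$ and $\delta\hat G$ over all points to the left of $y$, let $n_2(y)$ be the same for $\delta w$, and let $n=n_1+n_2$. The $T$, $\hat G$ and $w$ components of $D_{\mathbf U}\Phi\,\delta\mathbf U$ are bounded respectively by
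\[
C\int_0^\sigma n(Y)\,d\sigma',\qquad C\int_0^yn\,dy',\qquad Cn_1(Y)+C\int_0^\sigma n(Y)\,d\sigma'.
\]
For $N\ge1$ we have $\int_0^\sigma\exp(NY)\,d\sigma'\le CN^{-1/2}\exp(NY(\sigma,a))$. Hence $(D_{\mathbf U}\Phi)^2$ has norm $O(N^{-1/2})$ for the norm $\sup_y\exp(-Ny)n(y)$, and $1-D_{\mathbf U}\Phi$ is invertible for every $k$. By \eqref{E:COMP}, the constant $C$ above depends only on $k$ and on low norms of $(\mathbf U,z)$, at the price of an extra term $C_k\|(\mathbf U,z)\|_{k+3}\|\delta\mathbf U\|_{1}$. So the inverse is tame, and (H1), (H2) of Appendix~\ref{A:TAME} give the solution map.

It remains to gain a derivative in $y$. By \eqref{E:S1}--\eqref{E:S2},
\[
\bar W_y=X_y\,\frac{\hat G-X_{tt}-\bar W_t}{\bar W}-X_{ty}\qquad(y>y_a).
\]
This is $\sigma^{-j}$ times a continuous function which is smooth in $t$. The map $y\mapsto(y-a)_+^{-1/2}$ is continuous with values in $L^{3/2}(A_1)$, and $\bar W=0$ at $y=a\in A_1$. Since $m\in L^3$, we get $\hat\rho_y=2\Ev\int_{A(y)}m\bar W_y\,da\in\X(C[0,1])$, with smooth tame dependence on $z$. The steady case is proved in the same way.
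\end{proof}

We have $G_x=\rho-\rho_++c\cos(\Om t)e'$. Hence $G$ and $G_x$ are $C^1$ functions of $(t,x)$, with $\widehat{G_x}\in\X(C^1[0,1])$ and $\widehat{G_{xx}}\in\X(C[0,1])$. Denote by $T^1=T|_{\sigma=1}$ and $V^1=W|_{\sigma=1}$ the time and velocity of arrival at $x=1$.

\begin{lemma}\label{L:C1}
The functions $T^1-\tau$ and $V^1$ belong to $\X(C^1(A))$. So do the values of $J$ and $\dot J$ at $t=T^1$, for any solution of
\begin{equation}\label{E:JACOBI}
\ddot J=G_xJ+g
\end{equation}
along the orbits with initial values in $\X(C^1(A))$ and $\hat g\in\X(C^1[0,1])$. All these maps are smooth tame.
\end{lemma}

\begin{proof}
In the variable $\sigma$, with $dt=T_\sigma\,d\sigma$, equation \eqref{E:JACOBI} is a linear system with coefficients in $\X(C(\Sigma))$. By the argument of Lemma~\ref{L:SHOOT}, its solution operator is smooth tame in that space.

Extend $G$ and $g$ slightly past the walls, where $X=y$. By classical ODE theory $x(t;\tau,a)$ and $J$ are $C^1$ in $a$. The derivative $x_a$ at fixed $t$ solves \eqref{E:JACOBI} with $g=0$, and $J_a$ solves it with source $(G_{xx}J+g_x)x_a$. Their initial values lie in $\X(C(A))$. Thus $x_a$, $\dot x_a$, $J_a$, $\dot J_a$, as functions of $(\tau,\sigma,a)$, are smooth tame with values in $\X(C(\Sigma))$. At $x=1$ we have $T^1_a=-x_a/V^1$, $V^1_a=\dot x_a+GT^1_a$ and $\pa_a(J|_{t=T^1})=J_a+\dot JT_a^1$, and similarly for $\dot J$. This proves the lemma.
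\end{proof}

For a function of $(\tau,a)$ put $\tilde u(\tau,a)=u(\tau-P(a),a)$. We abbreviate $\widetilde{T^1}$ and $\widetilde{V^1}$ to $\tilde T$ and $\tilde V$. The {\em matching error} is
\[
\M=(\M_1,\M_2)=(\Ev\tilde T,\ \Od\tilde V)\in\X(C^1(A))^2 .
\]
If $\M(\cdot,a)=0$, then $V(\cdot,1,a)=\tilde V\circ\tilde T^{-1}$ is even in $t$, so the two branches of the contour are exchanged by the reflection at $x=1$. At $x=0$ this holds automatically, because $\xi$ is even.

\subsection{Variation formulas}

The field $Z=x_\tau$ solves \eqref{E:JACOBI} with $g=0$. Differentiating $x(T;\tau,a)=X(T,Y)$ in $\tau$ gives $Z=-WT_\tau$. Define the even, nowhere vanishing function
\[
\zeta=-h_\tau\,(\hat G-X_{tt})(h,a)\ \text{ on }A_1,\qquad \zeta=h_\tau\,(a+\xi(h,a))\ \text{ on }A_2 .
\]
We encode a variation $(\delta h,\delta\xi)$ by an odd function $u$ and an even function $Q_0$:
\begin{equation}\label{E:UQ}
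u=\frac{\delta h}{h_\tau}+1_{A_1}\frac{\delta\xi_t(h,a)}{\zeta},\qquad Q_0=\zeta\,\delta\xi(h,a).
\end{equation}
This change of unknowns and its inverse are smooth tame on $\X(C^1(A))^2$.

Let $Z_1$ solve \eqref{E:JACOBI} with $g=0$ and initial values $(Z_1,\dot Z_1)=(1/\zeta,0)$ on $A_1$ and $(0,1/\zeta)$ on $A_2$. Let $J_g$ solve \eqref{E:JACOBI} with zero initial values. Given $Q_0$ and $g$, we define
\begin{gather}
S=\frac{Z_1}Z\Big|_{t=T^1},\qquad I_1g=\frac{J_g}Z\Big|_{t=T^1},\qquad I_2g=\int_0^1T_\tau\,(X_y\hat g)(T,Y)\,Y_\sigma\,d\sigma,\notag\\
Q=Q_0+\int_0^\sigma T_\tau\,(X_y\hat g)(T,Y)\,Y_\sigma\,d\sigma',\qquad q=\frac Q{T_\tau},\label{E:Q}\\
\Gamma[Q]=2\Ev\int_0^y\!\!\int_{A(y')}m\,\frac{X_y\bar q}{\bar W}\,da\,dy',\qquad B\nu=2\Ev\int_0^y\!\!\int_{A(y')}\nu\,X_y\bar W\,da\,dy' .\notag
\end{gather}
These expressions make sense for $\hat g\in\X(C[0,1])$ and $Q_0\in\X(C(A))$. As in the proof of Lemma~\ref{L:SHOOT}, $\Gamma[Q]$ and $B\nu$ then belong to $\X(C^1[0,1])$.

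\begin{lemma}\label{L:VAR}
Let $g$ be the variation of $G$ at fixed $(t,x)$ caused by a variation of the data. Put $\theta=u+SQ_0+I_1g$ and $Q^1=Q_0+I_2g$. Then
\begin{gather}
\delta T^1=T^1_\tau\,\theta,\qquad \delta V^1=\frac{Q^1}{V^1T^1_\tau}+V^1_\tau\,\theta,\label{E:WALL}\\
\hat g=\Gamma[Q]+B\,\delta m+\delta c\,\cos(\Om t)e(X).\label{E:POISLIN}
\end{gather}
Given $(Q_0,\delta m,\delta c)$, the equations \eqref{E:Q} and \eqref{E:POISLIN} have only one solution $\hat g\in\X(C[0,1])$.
\end{lemma}

\begin{proof}
The variation $J=\delta x$ at fixed time solves \eqref{E:JACOBI}. We differentiate \eqref{E:START} to find its initial values. On $A_1$,
\[
(Z,\dot Z)=(0,\zeta),\qquad (J,\dot J)=(\delta\xi,\ \zeta u).
\]
On $A_2$,
\[
(Z,\dot Z)=(-\zeta,\ (\xi_t-G)h_\tau),\qquad (J,\dot J)=(uZ,\ u\dot Z+\delta\xi).
\]
In both cases $J=uZ+Q_0Z_1+J_g$. The Wronskian $\dot ZJ-Z\dot J$ starts at $Q_0$ and has time derivative $-Zg=WT_\tau g$. Since $W\,dt=X_yY_\sigma\,d\sigma$, it equals $Q$.

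At $x=1$ we have $\delta T^1=-J/V^1=T^1_\tau J/Z$, $\delta V^1=\dot J+G\,\delta T^1$ and $V^1_\tau=\dot Z+GT^1_\tau$. This gives \eqref{E:WALL}.

Let $\delta V$ be the variation of the graph $V$ at fixed $(t,x)$. Then $\dot J=\delta V+V_xJ$ and $\dot Z=V_xZ$, so that
\begin{equation}\label{E:DV}
\delta V=-Q/Z=q/W .
\end{equation}
The variation of $\rho$ at fixed $x$ is $\delta\hat\rho-\hat\rho_y\,\delta X/X_y$. The function $\delta\bar W-\bar W_y\,\delta X/X_y$ differs from $\widehat{\delta V}$ by $\delta X_t-X_{ty}\,\delta X/X_y$, which is odd in $t$. Hence the variation of $\rho$ equals $2\Ev\int_{A(y)}(m\bar q/\bar W+\delta m\,\bar W)\,da$, and \eqref{E:POISLIN} follows by integration in $x$.

Finally, $\int_{A(y)}|m|/\bar W\,da$ is bounded. The difference of two solutions therefore satisfies $\sup_t|\hat g(t,y)|\le C\int_0^y\sup_t|\hat g|\,dy'$, and so it vanishes.
\end{proof}

The main estimate rests on the next two identities. The first is Amp\`ere's law. The second trades a derivative in the label for a derivative in time.

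\begin{lemma}\label{L:ID}
Let $\hat g\in\X(C[0,1])$ and $Q_0\in\X(C(A))$ be even. Then
\begin{gather}
\pa_t\Gamma[Q]=-2\Od\int_{A(y)}m\,\bar q\,da,\label{E:AMP}\\
\pa_aI_2g=-\pa_\tau\int_0^1x_a\,\hat g(T,Y)\,T_\sigma\,d\sigma-1_{A_1}h_\tau\,(X_y\hat g)(h,a).\label{E:DA}
\end{gather}
\end{lemma}

\begin{proof}
Along an orbit $dT/dy=X_y/\bar W$, so \eqref{E:Q} reads $\pa_t(X_y\bar q/\bar W)+\bar q_y=X_y\hat g$. Integrate from $y_a$ to $y$ and take odd parts. Both $X_y\hat g$ and $\bar q(\cdot,y_a,a)=(Q_0/h_\tau)\circ h^{-1}$ are even, which gives \eqref{E:AMP}.

By density it is enough to prove \eqref{E:DA} for $\hat g\in\X(C^1[0,1])$. We have $I_2g=-\int_h^{T^1}x_\tau g\,dt$ and $\pa_a(x_\tau g)=\pa_\tau(x_ag)$. Thus
\[
\pa_a\int_h^{T^1}x_\tau g\,dt=\pa_\tau\int_h^{T^1}x_ag\,dt+\Big[g\,(x_\tau T_a-x_aT_\tau)\Big]_{\sigma=0}^{\sigma=1}.
\]
At a wall $(x_\tau,x_a)=-\dot x\,(T_\tau,T_a)$, so the bracket vanishes there. At a turning point $x_\tau=0$ and $x_a=X_y$.
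\end{proof}

For a steady solution, \eqref{E:DV} shows that $Q_0$ is the variation of the energy. By \eqref{E:WALL}, $S$ is then the derivative of the flight time with respect to the energy. At the prepared wave $S=\Pi'(E(a))\ne0$, and therefore $\av S\ne0$ for all solutions considered below.

\section{Existence of time-periodic solutions}\label{S:EXIST}

In this section we write $g$ for $\hat g$, and $C_0=\{g\in C[0,1]:g(0)=0\}$.

\subsection{Steady states with a Cantor profile}\label{S:CANTOR}

At a steady solution and for $g\in C_0$, define $K_0g=\Gamma[Q]$ with $Q_0=-I_1g/S$. This operator maps $C_0$ boundedly into $C^1[0,1]$, so it is compact on $C_0$. It depends continuously on $(\xi,m)\in C^1(A)\times L^3(A)$ in operator norm.

\begin{lemma}\label{L:STEADY}
There are a finite-dimensional space $M\subset C_c^\infty(A_*)$ and a smooth map $(\chi,m')\mapsto(\xi,\nu)\in C^1(A)\times M$, defined near $(1,0)\in L^3(A)^2$ and vanishing at that point, such that the steady solution with
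\[
m=\chi\,(m_0+\nu)+m'
\]
satisfies $T^1=\tau+P$ on $A$ and $\hat G(1)=0$. Moreover, there is a bounded linear map $\varpi:C_0\times M\to\R^{d_0}$ such that at all these solutions
\[
L_0(g,\nu)=\big(g-K_0g-B(\chi\nu),\ g(1),\ \varpi(g,\nu)\big)
\]
is an isomorphism from $C_0\times M$ onto $C_0\times\R\times\R^{d_0}$.
\end{lemma}

\begin{proof}
We work first at the prepared wave. The operator $g\mapsto(g-K_0g,g(1))$ from $C_0$ to $C_0\times\R$ is Fredholm, and its range contains elements with nonzero second component. By Lemma~\ref{L:DENSE}, the functions $B\nu$ with $\nu\in C_c^\infty(A_*)$ are dense in $C_0$. Hence, for a suitable finite-dimensional $M$, the first two components of $L_0$ form a surjective Fredholm operator. Let $\varpi$ be a projection onto its kernel. Then $L_0$ is an isomorphism, and it remains one nearby.

We claim that the derivative of $(\xi,\nu)\mapsto(T^1-\tau-P,\hat G(1))\in C^1(A)\times\R$ has a bounded right inverse. Given $(r,r')$, solve $L_0(g,\delta\nu)=(\Gamma[r/S],r',0)$. Then $g\in C^1[0,1]$, and $Q_0=(r-I_1g)/S$ lies in $C^1(A)$ by Lemma~\ref{L:C1}. By the uniqueness in Lemma~\ref{L:VAR}, $g$ is the variation of the field caused by $\delta\xi=Q_0/\zeta$ and $\delta\nu$. By \eqref{E:WALL}, this variation is mapped to $(r,r')$. The implicit function theorem in Banach spaces completes the proof.
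\end{proof}

Let $\Om$ be large and put
\[
\gamma=\Om^{-b},\qquad\chi=1_{\D_\gamma}.
\]
Choose $a_0\in A_*$ and an integer $\ell$ with $\Om P(a_0)=\ell\pi$, and let $\vartheta(a)=\Om P(a)-\ell\pi$. For $\kappa>0$ small, depending on $\Om$, we set
\[
\D=\D_{\kappa^2}\supset\D_\gamma,\qquad \Lay=\{a\in A_*\cap\D:\ \kappa\le\vartheta(a)\le2\kappa\},
\]
and define $\Lambda>0$ by
\begin{equation}\label{E:NORM}
\frac{2\Lambda}\Om\int_\Lay\frac{da}{\vartheta(a)}=1 .
\end{equation}
By \eqref{E:GAPS}, for fixed $\Om$ the measure of the layer $\Lay$ is comparable to $\kappa$. Hence $\Lambda$ stays bounded as $\kappa\to0$. From now on the weight always has the form
\begin{equation}\label{E:WEIGHT}
m=\chi\,(m_0+\nu)+\lambda\Lambda1_\Lay,\qquad\nu\in M,\quad 0\le\lambda\le3 .
\end{equation}
In particular $m$ is bounded and supported in $\D$.

Let $z_\lambda$ be the steady solution given by Lemma~\ref{L:STEADY} for $m'=\lambda\Lambda1_\Lay$. Then $z_0$ does not depend on $\kappa$, and it tends to the prepared wave as $\Om\to\infty$. For fixed $\Om$, both $z_\lambda-z_0$ and $\pa_\lambda z_\lambda$ are $O(\kappa^{1/3})$. By \eqref{E:GAPS} and the choice of $b$, the weight of $z_\lambda$ satisfies
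\begin{equation}\label{E:MCLOSE}
\lim_{\Om\to\infty}\ \limsup_{\kappa\to0}\ \sup_\lambda\|m-m_0\|_{W^{\beta,p}(A)}=0 .
\end{equation}

At a steady solution we write $\fs(y,a)=T-\tau$ for the flight time from $y_a$ to $y$. Let $\fs_0(x)$ be the flight time of the contour $a_0$ of $z_0$, as a function of $x$. Its derivative $1/V$ is bounded below and bounded in $C^1$, uniformly in $\Om$. Hence $\int_0^1\sin^2(\Om\fs_0)\,dx=\frac12+O(\Om^{-1})$. The function $\sin(\Om\fs_0)$ vanishes at both walls, so we can fix $e\in C_c^\infty(0,1)$ with
\[
\sup|e-\sin(\Om\fs_0)|\le\Om^{-1}.
\]

\subsection{Estimates on the response operator}

Let $z$ be close to some $z_\lambda$. Given $g$, an even function $r_1$ and an odd function $r_2$, we want to find $(u,Q_0)$ such that
\begin{equation}\label{E:COHOM}
\Ev\tilde\theta=r_1,\qquad\Od\widetilde{Q^1}=r_2\qquad\text{for }a\in\D .
\end{equation}
Let $\Theta$ be smooth, equal to $0$ near $0$ and to $1$ outside $(-1,1)$, and put
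\[
\omega_n(a)=\frac{\Theta(\kappa^{-2}n^b\sin n\Om P)}{\sin n\Om P}.
\]
Then $\omega_n=1/\sin n\Om P$ on $\D$, $|\omega_n|\le Cn^b$, and $\|\omega_n\|_{C^1(A)}$ grows polynomially in $n$. We define successively
\begin{equation}\label{E:SOLVE}
\begin{aligned}
&Q_0-\av{Q_0}=\sum_{n\ge1}\omega_n\alpha_n\cos n\Om\tau,&&\text{where }\ r_2-\Od\widetilde{I_2g}=\sum_{n\ge1}\alpha_n\sin n\Om\tau,\\
&\av{Q_0}\ \text{ by the condition}&&\av{SQ_0+I_1g}=\av{r_1},\\
&u=-\sum_{n\ge1}\omega_n\alpha_n'\sin n\Om\tau,&&\text{where }\ r_1-\Ev\,(SQ_0+I_1g)^{\sim}=\sum_{n\ge1}\alpha_n'\cos n\Om\tau .
\end{aligned}
\end{equation}
The second step uses $\av S\ne0$. The addition formulas for sine and cosine show that \eqref{E:COHOM} holds. By Lemma~\ref{L:C1}, $(u,Q_0)\in\X(C^1(A))^2$ is a smooth tame function of $z$, $g\in\X(C^1[0,1])$ and $r\in\X(C^1(A))^2$. The same is true with $C$ in place of $C^1$ for $g$, $r$, $u$ and $Q_0$.

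The {\em response operator} is
\[
Kg=\Gamma[Q],\qquad\text{with $Q_0$ given by \eqref{E:SOLVE} for }r=0 .
\]
It acts on even elements of $\X(C_0)$. Let $\mathcal G^k$ be the completion of this space in the norm $\|g\|_k=\sup_y\|g(\cdot,y)\|_{H^k(\Sb)}$. Put $|z|_k=1+\|(h-\tau,\xi)\|_{C^k(\Sb;C^1(A))}$ and $k_0=b+1$. The following estimate is the core of the proof.

\begin{proposition}\label{P:KEY}
Fix $\Om$, $\kappa$ and a steady solution $z_\lambda$. There are $d$ and a neighbourhood of $z_\lambda$ in which, for $m$ of the form \eqref{E:WEIGHT} and all integers $k\ge k_0$,
\[
\|Kg\|_k\le\tfrac12\|g\|_k+C_k|z|_{k+d}\|g\|_{k_0}.
\]
\end{proposition}

\begin{proof}
In this proof l.o.t.\ denotes terms bounded by $C|z|_{k+d}\|g\|_{k_0}$. All coefficients are tame functions of $z$, so we may apply \eqref{E:COMP} to them.

Since $|\omega_n|\le Cn^b$, we have $\sup_{\sigma,a}\|Q\|_{H^1}\le C\|g\|_{k_0}$. In particular $\av{Q_0}$ and $\av{Kg}$ are bounded by $C\|g\|_{k_0}$. By Amp\`ere's law \eqref{E:AMP}, Minkowski's inequality and \eqref{E:Q},
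\begin{equation}\label{E:K1}
\|Kg\|_k\le C_k\int_\D\|Q_0-\av{Q_0}\|_{H^{k-1}}\,da+C_k\|g\|_{k-1}+\text{l.o.t.}
\end{equation}

Let $\mathsf i_n(a)$ be the complex Fourier coefficients of $I_2g$, so that $|\alpha_n|\le C|\mathsf i_n|$. By the definition of $I_2$ and by \eqref{E:DA},
\begin{equation}\label{E:K2}
\sup_a\big(\|I_2g\|_{H^k}+\|\pa_aI_2g\|_{H^{k-1}}\big)\le C_k\|g\|_k+\text{l.o.t.}
\end{equation}
We bound the norm inside the integral in \eqref{E:K1} by the sum of the norms of its Fourier modes. The modes $n\le n_0$ contribute l.o.t., with a constant depending on $n_0$. By \eqref{E:AVG}, the Cauchy--Schwarz inequality and \eqref{E:K2}, the remaining modes contribute at most
\begin{align*}
C_k\sum_{n>n_0}n^{k-1}\int_\D\frac{|\mathsf i_n|\,da}{|\sin n\Om P|}
&\le C_k\int_A\sum_{n>n_0}\frac{\log n}n\big(n^k|\mathsf i_n|+n^{k-1}|\pa_a\mathsf i_n|\big)\,da\\
&\le C_k\Big(\sum_{n>n_0}\frac{\log^2n}{n^2}\Big)^{1/2}\|g\|_k+\text{l.o.t.}
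\end{align*}
Choose $n_0$ so that the coefficient of $\|g\|_k$ is small, and interpolate $\|g\|_{k-1}$ between $\|g\|_k$ and $\|g\|_0$.
\end{proof}

\subsection{Inversion of the linearised field equation}

We measure the amplitude of a field by
\[
\mathsf A(G)=2\Big\langle\cos(\Om t)\int_0^1e(x)G(t,x)\,dx\Big\rangle .
\]
For a function of $(t,y)$, the integral is taken with $x=X(t,y)$. Consider the operator
\[
L(z)(g,\nu,c)=\Big(g-Kg-B(\chi\nu)-c\cos(\Om t)e(X),\ \av{g(\cdot,1)},\ \mathsf A(g),\ \varpi(\av g,\nu)\Big).
\]

At a steady solution $z_\lambda$ the operator $K$ is diagonal in time frequency:
\[
K(g\cos n\Om t)=(K_ng)\cos n\Om t\qquad\text{for }g\in C_0 .
\]
Here $K_0$ is the operator of Section~\ref{S:CANTOR}. For $n\ge1$ we write $\fs=\fs(y,a)$, $\fs'=\fs(y',a)$ and $dx'=X_y(y')\,dy'$. Then \eqref{E:SOLVE} gives, on $\D$,
\[
Q_0=-\frac{\cos n\Om\tau}{\sin n\Om P}\int_{y_a}^1g\sin n\Om(P-\fs')\,dx' .
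\]
Inserting this in \eqref{E:Q} and \eqref{E:AMP}, we obtain
\begin{equation}\label{E:KN}
K_ng(y)=\frac2{n\Om}\int_{A(y)}m\Big[\int_{y_a}^yg\sin n\Om(\fs-\fs')\,dx'-\frac{\sin n\Om\fs}{\sin n\Om P}\int_{y_a}^1g\sin n\Om(P-\fs')\,dx'\Big]da .
\end{equation}

\begin{lemma}\label{L:BLOCK}
Let $\Om$ be large, and let $\kappa$ be small depending on $\Om$. Then for $1\le\lambda\le3$ the following statements hold.
\begin{enumerate}
\item[(a)] $L(z_\lambda):\mathcal G^k\times M\times\R\to\mathcal G^k\times\R^{2+d_0}$ is an isomorphism for every $k\ge k_0$.
\item[(b)] The system $g=K_1g+c\,e(X)$, $\int_0^1e(X)g\,X_y\,dy=1$ has a unique solution $(g,c)$. The function $c=c_0(\lambda)$ has a zero $\lambda_*\in(1,3)$ with $c_0'(\lambda_*)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We split $K_n=K_n^{\rm bulk}+\lambda K_n^{\rm lay}$ according to \eqref{E:WEIGHT}. All operator norms are taken on $C_0$. By \eqref{E:AVG} with $u=1$ and $\gamma=\Om^{-b}$,
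\[
\|K_n^{\rm bulk}\|\le C\,\frac{\log(n\Om)}{n\Om},
\]
with $C$ independent of $\Om$ and $\kappa$. Moreover,
\[
\|K_n^{\rm lay}\|\le\frac{2\Lambda}{n\Om}\int_\Lay\Big(1+\frac1{|\sin n\vartheta|}\Big)da .
\]
If $n\le\kappa^{-1/2}$, then by \eqref{E:NORM} the right-hand side is $n^{-2}(1+o(1))$ as $\kappa\to0$. If $n>\kappa^{-1/2}$, then by \eqref{E:AVG} it is at most $C(\Om)n^{-1}\log n$. Since $\lambda\le3$, we conclude that
\begin{equation}\label{E:HIGH}
\|K_n\|\le\tfrac78\quad\text{ and }\quad\|K_n\|\le C(\Om)\,\frac{\log n}n\qquad\text{for all }n\ge2 .
\end{equation}

Now let $n=1$. On $\Lay$ we have
\[
-\frac{\sin\Om(P-\fs')}{\sin\Om P}=\frac{\sin(\Om\fs'-\vartheta)}{\sin\vartheta}.
\]
By \eqref{E:KN} and \eqref{E:NORM}, as $\kappa\to0$ the operator $K_1^{\rm lay}$ converges in norm to the rank-one operator $g\mapsto\sin(\Om\fs_0)\int g\sin(\Om\fs_0)\,dx$. Hence
\[
K_1g=\lambda\,e(X)\int_0^1e(X)g\,X_y\,dy+\mathcal Rg,
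\]
where $\|\mathcal R\|$ is as small as we wish if we first take $\Om$ large and then $\kappa$ small.

The same is true of $\|\pa_\lambda\mathcal R\|$. Indeed, \eqref{E:KN} is a smooth function of $(X_y,\fs,\nu)$. For fixed $\Om$ its derivative is bounded uniformly in $\kappa$, because $\int|m|/|\sin\Om P|\,da$ is. The dependence on $\lambda$ through $z_\lambda$ therefore contributes only $O(\kappa^{1/3})$.

The $n=1$ block of $L(z_\lambda)$ is the system
\[
(1-\mathcal R)g=r+(c+\lambda r')\,e(X),\qquad\int_0^1e(X)g\,X_y\,dy=r' .
\]
The function $\varrho(\lambda)=\int_0^1e(X)\,[(1-\mathcal R)^{-1}e(X)]\,X_y\,dy$ is $C^1$-close to the constant $\frac12$. So this system is uniquely solvable, and $c_0(\lambda)=1/\varrho(\lambda)-\lambda$ is $C^1$-close to $2-\lambda$. This proves (b).

The $n=0$ block is the isomorphism $L_0$. For $n\ge2$ we write $(1-K_n)^{-1}=1+K_n(1-K_n)^{-1}$. The Fourier coefficients of $r\in\mathcal G^k$ satisfy $\sup_y|r_n|\le Cn^{-k}\|r\|_k$. By \eqref{E:HIGH}, the norms $\|K_n(1-K_n)^{-1}\|$ are square summable. Hence the inverse is bounded on $\mathcal G^k$, which proves (a).
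\end{proof}

We now fix such $\Om$ and $\kappa$, and write $z_*=z_{\lambda_*}$.

\begin{lemma}\label{L:INV}
For $z$ near $z_*$, with $m$ of the form \eqref{E:WEIGHT}, the operator $L(z)$ is invertible on smooth functions, and $L(z)^{-1}$ is a smooth tame family.
\end{lemma}

\begin{proof}
Let $\mathbf x=(g,\nu,c)$ and $L_\alpha=(1-\alpha)L(z_*)+\alpha L(z)$ for $0\le\alpha\le1$. By Proposition~\ref{P:KEY},
\begin{equation}\label{E:APR}
\|\mathbf x\|_k\le2\|L_\alpha\mathbf x\|_k+C_k|z|_{k+d}\|\mathbf x\|_{k_0}\qquad(k\ge k_0).
\end{equation}
The family $L(z)$ is smooth tame. Hence there is $k_1\ge k_0$ such that $\|(L(z)-L(z_*))\mathbf x\|_{k_0}\le o(1)\|\mathbf x\|_{k_1}$ as $z\to z_*$. Using Lemma~\ref{L:BLOCK}(a), and then \eqref{E:APR} with $k=k_1$, we get
\[
\|\mathbf x\|_{k_0}\le C\|L(z_*)\mathbf x\|_{k_0}\le C\|L_\alpha\mathbf x\|_{k_1}+o(1)\|\mathbf x\|_{k_0}.
\]
For $z$ close to $z_*$ we absorb the last term. Inserting the result in \eqref{E:APR} gives
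\[
\|\mathbf x\|_k\le C_k\big(\|L_\alpha\mathbf x\|_k+|z|_{k+d}\|L_\alpha\mathbf x\|_{k_1}\big)\qquad(k\ge k_1).
\]
By the method of continuity, $L(z)$ is invertible for each $k\ge k_1$, and the last estimate says that its inverse is tame. The inverse is continuous in $z$ by the resolvent identity, so (H1) applies.
\end{proof}

\subsection{The Nash--Moser argument}

We only need $\M$ to vanish on $\D$. Let $\mathcal N$ be the Banach space of functions in $C^1(A)$ which vanish on $\D$. We introduce an additional unknown $\mathbf n\in\X(\mathcal N)^2$ with the same parities as $\M$. For $\mathbf w=(h,\xi,\nu,c,\mathbf n)$, and $m$ given by \eqref{E:WEIGHT}, we set
\[
\F(\mathbf w,\lambda)=\big(\M-\mathbf n,\ \av{\hat G(\cdot,1)},\ \mathsf A(G)\big).
\]
This map is smooth tame. The steady solutions $z_\lambda$, completed by $\mathbf n=0$, form a smooth curve $\mathbf w_\lambda$ with $\F(\mathbf w_\lambda,\lambda)=0$.

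\begin{lemma}\label{L:APPROX}
Near $(\mathbf w_{\lambda_*},\lambda_*)$ there are smooth tame maps $\mathcal V(\mathbf w,\lambda)\mathbf r$, linear in $\mathbf r$, and $\mathcal Q(\mathbf w,\lambda)\{\mathbf n',\mathbf r\}$, bilinear in $(\mathbf n',\mathbf r)$, such that
\[
D_{\mathbf w}\F\,\mathcal V\mathbf r=\mathbf r+\big(\mathcal Q\{\M-\mathbf n,\mathbf r\},\,0,\,0\big).
\]
\end{lemma}

\begin{proof}
Let $\mathbf r=((\mathbf r_1,\mathbf r_2),r_3,r_4)$. Put $T_o=\Od\tilde T$ and $V_e=\Ev\tilde V$, and let primes denote $\tau$-derivatives. Define an even function $r_1$ and an odd function $r_2$ by
\[
T_o'r_1=\mathbf r_1,\qquad\frac{r_2}{V_eT_o'}+V_e'r_1=\mathbf r_2 .
\]
Let $Q^r$ be the function $Q_0$ produced by \eqref{E:SOLVE} for $g=0$. Using Lemma~\ref{L:INV}, solve
\[
L(z)(g,\delta\nu,\delta c)=(\Gamma[Q^r],r_3,r_4,0).
\]
The first component of this equation shows that $g$ lies in $\X(C^1[0,1])$, with smooth tame dependence. Now define $(u,Q_0)$ by \eqref{E:SOLVE} for this $g$ and $r$, and $(\delta h,\delta\xi)$ by \eqref{E:UQ}.

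By construction, $g$ solves \eqref{E:POISLIN} with $\delta m=\chi\,\delta\nu$. By the uniqueness in Lemma~\ref{L:VAR}, it is the true variation of the field. The last two components of $\F$ therefore vary by $r_3$ and $r_4$.

Next we insert $\tilde T=T_o+\M_1$ and $\tilde V=V_e+\M_2$ in \eqref{E:WALL}. This gives
\[
\delta\M=\Big(T_o'\Ev\tilde\theta,\ \ \frac{\Od\widetilde{Q^1}}{V_eT_o'}+V_e'\Ev\tilde\theta\Big)+\mathcal Q\{\M,\mathbf r\},
\]
where
\[
\mathcal Q\{\mathbf n,\mathbf r\}=\Big(\Ev(\mathbf n_1'\tilde\theta),\ \ \Od\Big(\mathbf n_2'\tilde\theta-\widetilde{Q^1}\,\frac{\mathbf n_2\tilde T'+V_e\mathbf n_1'}{\tilde V\tilde T'V_eT_o'}\Big)\Big).
\]
By \eqref{E:COHOM}, the first term in $\delta\M$ equals $(\mathbf r_1,\mathbf r_2)+\mathbf n^\sharp$ with $\mathbf n^\sharp\in\X(\mathcal N)^2$. The map $\mathcal Q$ acts pointwise in $a$, so $\mathcal Q\{\mathbf n,\mathbf r\}\in\X(\mathcal N)^2$ as well. We take $\delta\mathbf n=\mathbf n^\sharp+\mathcal Q\{\mathbf n,\mathbf r\}$ and $\mathcal V\mathbf r=(\delta h,\delta\xi,\delta\nu,\delta c,\delta\mathbf n)$.
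\end{proof}

\begin{proposition}\label{P:BRANCH}
There is a smooth curve $\eps\mapsto(\mathbf w(\eps),\lambda(\eps))$, starting at $(\mathbf w_{\lambda_*},\lambda_*)$, along which
\[
c=0,\qquad\M=0\ \text{ on }\D,\qquad\av{\hat G(\cdot,1)}=0,\qquad\mathsf A(G)=\eps .
\]
\end{proposition}

\begin{proof}
Define the smooth tame map
\[
\mathcal H(\mathbf u;\lambda,\eps)=\int_0^1D_{\mathbf w}\F(\mathbf w_\lambda+\alpha\eps\mathbf u,\lambda)\,\mathbf u\,d\alpha-(0,0,1).
\]
Then $\F(\mathbf w_\lambda+\eps\mathbf u,\lambda)=\eps\mathcal H+(0,0,\eps)$ and $D_{\mathbf u}\mathcal H=D_{\mathbf w}\F(\mathbf w_\lambda+\eps\mathbf u,\lambda)$. By Lemma~\ref{L:APPROX}, $\mathcal V$ is a right inverse of $D_{\mathbf u}\mathcal H$ up to an error which is bilinear in $(\mathcal H,\mathbf r)$. Also, $\mathcal H$ vanishes for $\lambda=\lambda_*$, $\eps=0$ and $\mathbf u=\mathcal V(\mathbf w_{\lambda_*},\lambda_*)(0,0,1)$. Thus (H3) gives a smooth solution $\mathbf u(\lambda,\eps)$ of $\mathcal H=0$ for $(\lambda,\eps)$ near $(\lambda_*,0)$.

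Let $c(\lambda,\eps)$ be the $c$-component of $\mathbf u(\lambda,\eps)$. At $\eps=0$, $\mathbf u$ is a variation of the steady solution $z_\lambda$ with $\delta\M=0$ on $\D$ and $\mathsf A(g)=1$. By \eqref{E:WALL} we have $\Od\widetilde{Q^1}=0$ on $\D$, so the oscillating part of $Q_0$ is given there by \eqref{E:SOLVE} with $r=0$. By \eqref{E:POISLIN}, the $\cos\Om t$ coefficient of $g$ then solves the system of Lemma~\ref{L:BLOCK}(b). Hence $c(\lambda,0)=c_0(\lambda)$.

Since $\lambda_*$ is a simple zero of $c_0$, we can solve $c(\lambda,\eps)=0$ for $\lambda=\lambda(\eps)$. We put $\mathbf w(\eps)=\mathbf w_{\lambda(\eps)}+\eps\mathbf u(\lambda(\eps),\eps)$.
\end{proof}

\subsection{Proof of the main theorem and Corollary~\ref{C:MAIN}}

{\em Proof of Theorem~\ref{T:MAIN}.} By Proposition~\ref{P:PREP} we may assume that the wave is prepared. We take $\Om$ large, then $\kappa$ small, then $\eps\ne0$ small, and use the solution of Proposition~\ref{P:BRANCH}. For $0\le x\le1$ we define $f$ by \eqref{E:ANSATZ}, with
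\[
\mathcal O_a(t)=\{(x,v):\ X(t,y_a)\le x\le1,\ -V(-t,x,a)<v<V(t,x,a)\}.
\]
Then $\int f\,dv=\rho$ and $G_x=\rho-\rho_+$.

{\em Step 1. Regularity and positivity.} The derivative $x_a$ is the Jacobi field of the variation $(\delta h,\delta\xi)=(h_a,1+\xi_a)$ with $g=0$. Let $Q^a=\dot Zx_a-Z\dot x_a$ be its Wronskian. It is constant along orbits, even in $\tau$, and uniformly close to its value $E'(a)\ne0$ at the prepared wave.

By \eqref{E:DV}, $\pa_aV$ has the sign of $E'(a)$, so the contours are nested. The map $(t,\tau,a)\mapsto(t,x,\dot x)$ is $C^1$ with Jacobian $-Q^a$. Hence the label is a $C^1$ function $\fa(t,x,v)$ on the region swept by the contours, and on the outgoing branches
\[
\nabla_{x,v}\fa=(\dot Z,-Z)/Q^a .
\]
On this region $f=F(\fa)$, where $F(a)=\int_{\{E(a')>E(a)\}}m(a')\,da'$. On each component of the complement $f$ is constant. Thus $f$ is Lipschitz, and it is constant along characteristics.

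By \eqref{E:MCLOSE}, $F$ is uniformly close to $\mu(E(a))$. At energies near $\Etop$ we have $m=\chi m_0\ge0$, and $m=0$ above $\Etop$. By (P1), $f\ge0$.

{\em Step 2. Extension to the torus.} Since $m$ is supported in $\D$, where $\M=0$, we have $f(t,x,v)=f(t,x,-v)$ at both walls. The current therefore vanishes at the walls, and the mass in $0\le x\le1$ is conserved. So $G(t,1)=\int_0^1(\rho-\rho_+)\,dx$ is constant. It is zero, because its mean is zero.

We extend $f$ by $f(t,-x,-v)=f(t,x,v)$ and $G$ as an odd function, both with period $2$ in $x$. This gives a Lipschitz solution of \eqref{E:V}--\eqref{E:P} with $G\in C^1$. Since $\mathsf A(G)=\eps\ne0$, the first time harmonic of $G$ is nonzero. Statements (a) and (b) follow.

{\em Step 3. Closeness.} So far we know only that $Q^a$ is continuous in $a$. We show that it is more regular on $\D$. At a non-isolated point $a$ of $\D$ both $\M$ and $\pa_a\M$ vanish. Applying \eqref{E:WALL} to the variation $x_a$, and taking into account the shift by $P(a)$, we get
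\[
\Ev\tilde\theta=P',\qquad\Od\widetilde{Q^a}=0 .
\]
Since $\sin n\Om P\ne0$ for all $n$, the second equation says that $Q^a$ does not depend on $\tau$. The mean of the first then gives $Q^a=P'/\av S$. Consequently, almost everywhere on the outgoing branches,
\[
\nabla_{x,v}f=m(\fa)\,\Xi,\qquad\Xi=-\Big|\frac{\av S}{P'}\Big|(\fa)\ (\dot Z,-Z).
\]
The incoming branches are obtained by time reversal.

By Lemma~\ref{L:C1} and its proof, $\Xi$ is a $C^1$ vector field. At the steady solutions $z_\lambda$ we have $(\dot Z,-Z)=(-G,v)$, and by Lemma~\ref{L:STEADY} the $C^1$ norms of $\Xi$ and $\fa$ are bounded uniformly in $\Om$ and $\kappa$. These bounds persist for small $\eps$, because the derivatives of $x$ and $Z$ in $(t,\tau,a)$ depend continuously on the data. We now write
\[
\nabla f-\nabla f_0=(m-m_0)(\fa)\,\Xi+\big(m_0(\fa)\,\Xi-\nabla f_0\big).
\]

At fixed $t$, the pair $(\tau,a)$ is a uniformly bi-Lipschitz coordinate system on finitely many Lipschitz domains. Since $\beta p<1$, indicator functions of such domains are multipliers on $W^{\beta,p}$. The first term is therefore bounded in $W^{\beta,p}$ by $C\|m-m_0\|_{W^{\beta,p}(A)}$, which is small by \eqref{E:MCLOSE}. The second term is piecewise Lipschitz with bounded norm, and it tends to zero uniformly. By interpolation it is small in $W^{\beta,p}$.

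Finally, $f-f_0$ is uniformly small and supported in a fixed bounded set. All these estimates are uniform in $t$, which proves (c). \qed

\medskip
{\em Proof of Corollary~\ref{C:MAIN}.} We take the initial datum $f(0)$ from Theorem~\ref{T:MAIN}. Lipschitz, compactly supported solutions of the Cauchy problem are unique, so its solution is the periodic one. The limit in the statement is then an average over one period. If its infimum over $G_\infty$ were zero, then by the triangle inequality and continuity all the functions $G(t,\cdot)$ would be translates of one another.

These functions are odd, and they are not identically zero. A nonconstant continuous function on $\T$ has only finitely many odd translates. By continuity in $t$, $G$ would then be independent of time, which contradicts Theorem~\ref{T:MAIN}(b). \qed

\begin{remark}
The solutions bifurcate from the steady state $z_*$, which has an oscillating linear mode of frequency $\Om$. This is consistent with the absence of embedded eigenvalues proved in~\cite{HM}, because the profile of $z_*$ is neither $C^2$ nor piecewise strictly monotone.
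\end{remark}

\appendix

\section{Proof of Proposition~\ref{P:PREP}}\label{A:PREP}

Let $R[\mu](u)=\int\mu(\frac12v^2-u)\,dv$. Even steady states with $\varphi(0)=0$ correspond to the solutions of
\begin{equation}\label{E:ODE}
\varphi''=R[\mu](\varphi)-\rho_+,\qquad\varphi(0)=\varphi'(0)=0,
\end{equation}
which satisfy $\varphi'(1)=0$. For $\nu\in C_c^\infty(A_*)$ let $\mu_\nu(E)=\int1_{\{a^2/2>E\}}\nu(a)\,da$. This function is constant for $E\le\frac12$ and zero for $E\ge2$. For $u>-\frac12$ we have $R[\mu_\nu](u)=2\int\nu(a)\sqrt{a^2+2u}\,da$.

Let $(\mu,\varphi)$ be a steady state satisfying $(\varphi)$. Denote by $\psi_\nu$ the variation of the solution of \eqref{E:ODE} in the direction $\mu_\nu$:
\[
\psi_\nu''-R[\mu]'(\varphi)\psi_\nu=R[\mu_\nu](\varphi),\qquad\psi_\nu(0)=\psi_\nu'(0)=0 .
\]
By Lemma~\ref{L:DENSE}, the $\psi_\nu$ are dense in $\mathcal C=\{\psi\in C^2[0,1]:\psi(0)=\psi'(0)=0\}$. In particular there is $\nu_0$ with $\psi_{\nu_0}'(1)\ne0$. Gronwall's inequality and the intermediate value theorem give the following statement.
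\begin{enumerate}
\item[$(\star)$] Let $\tilde\mu$ be a smooth profile with the decay in $(\mu)$, and suppose that $\epsilon=\sup|R[\tilde\mu]-R[\mu]|$, taken near the range of $\varphi$, is small. Then there is a steady state with background $\rho_+$, profile $\tilde\mu+\alpha\mu_{\nu_0}$ and potential $\tilde\varphi$, such that $|\alpha|+\|\tilde\varphi-\varphi\|_{C^2}\le C\epsilon$.
\end{enumerate}
Condition $(\varphi)$ is preserved by such perturbations.

{\em Flattening.} Let $0\le\Theta_0\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. To flatten $\mu$ at the energy $E_*$ and scale $r$ means to replace it by
\[
\tilde\mu(E)=\mu(E)+\Theta_0\Big(\frac{E-E_*}r\Big)\big(\mu(E_*)-\mu(E)\big).
\]
This preserves positivity. The change in $\mu$ is $O(r)$, and it affects a set of velocities of length $O(r^{1/2})$. So $(\star)$ applies with $\epsilon=O(r^{3/2})$.

The function $(\tilde\mu-\mu)(\frac12v^2-\tilde\varphi)$ has first derivatives $O(1)$ and second derivatives $O(r^{-1})$. Since the critical points of the energy are nondegenerate, its support has measure $O(r|\log r|)$. By interpolation its $W^{1+\beta,p}$ norm is $O(r^{-\beta}(r|\log r|)^{1/p})$, which tends to zero. The changes of $f_0$ due to $\alpha\mu_{\nu_0}$ and to $\tilde\varphi-\varphi$ tend to zero in $W^{2,p}$, by $(\mu)$. All of these changes also tend to zero in the weighted $L^1$ norm.

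{\em Step 1. Critical energies and the tail.} We flatten at $E_*=\Emin$ and at $E_*=0$. We also multiply the profile by $\Theta_1(E/\Etop)$. Here $\Theta_1$ is smooth, equal to $1$ on $(-\infty,\frac12]$, positive on $(-\infty,1)$ and zero on $[1,\infty)$, with $\Theta_1'/\Theta_1\to-\infty$ at $1$. By $(\mu)$, we can take $\Etop$ so large that this cutoff changes $R[\mu]$ by at most $r^{3/2}$, and changes $f_0$ by at most $r$ in $W^{2,p}$ and in the weighted $L^1$ norm.

Now apply $(\star)$. The minimal energy moves by $O(r^{3/2})\ll r$. So the new profile is constant near $0$ and near the new $\Emin$, and it satisfies (P1). The new potential is smooth. Steps 2 and 3 preserve all these properties.

{\em Step 2. Making the zeros of $\Pi'$ simple.} Let $[E_1,E_2]\subset(\Emin,0)$ contain the trapped part of $\operatorname{supp}\mu'$ in its interior. We have $\Pi'(E)=-J/\dot x$, evaluated when the orbit reaches $x=1$. Here $J$ solves $\ddot J=\varphi''(x(t))J$ with $J=-1/\varphi'(x_E)$ and $\dot J=0$ at the turning point. Since $\varphi$ is smooth, it follows that for $\tilde\varphi$ close to $\varphi$
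\begin{equation}\label{E:TWIST}
\sup_{[E_1,E_2]}|\Pi_{\tilde\varphi}'-\Pi_\varphi'|\le C\|\tilde\varphi-\varphi\|_{C^2}.
\end{equation}
Hence the variation of $\Pi'(E)$ in the direction $\psi$ extends to a bounded functional on $\mathcal C$. If $\psi$ is supported in $(x_E,1)$, this functional equals $3\int\psi\,(2E+2\varphi)^{-5/2}dx$. It is therefore nonzero on the hyperplane $\{\psi\in\mathcal C:\psi'(1)=0\}$.

The $\psi_\nu$ which lie in this hyperplane are dense in it. So for each $E\in[E_1,E_2]$ one of them changes $\Pi'(E)$ to first order, and by compactness finitely many of them suffice for all $E$. The implicit function theorem, using the direction $\nu_0$, then gives a smooth finite-dimensional family of steady states with profiles $\mu+\mu_\nu$. Along this family, the derivative of $\Pi'(E)$ with respect to the parameters is nonzero for every $E\in[E_1,E_2]$. By the parametric form of Sard's theorem, there are arbitrarily small parameters for which $\Pi'$ has only simple zeros in $[E_1,E_2]$. We fix such a state.

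{\em Step 3. Removing the zeros.} We flatten at each of these finitely many zeros, at a new small scale $r$, and apply $(\star)$. At distance at least $r/2$ from the zeros we had $|\Pi'|\ge r/C$. By \eqref{E:TWIST}, $\Pi'$ changes only by $O(r^{3/2})$, so it still does not vanish there. The new profile is constant within distance $r$ of the zeros. Since $\Pi'<0$ on $(0,\infty)$, this proves (P2). \qed

\section{Tame maps}\label{A:TAME}

For a Banach space $\mathfrak B$, Fourier series show that $\X(\mathfrak B)$, graded by the $C^k$ norms, is a tame Fr\'echet space. The same holds for its even and odd subspaces. Let $\mathfrak B$ be the space of continuous functions on a compact set, or $\mathfrak B=C^1(A)$. Then products, time derivatives, composition with fixed smooth functions, composition in the time variable, and inversion of diffeomorphisms of $\Sb$ are smooth tame. This follows from~\cite[Part II, \S2]{Ha}, applied with the extra variable as a parameter and, in the case of $C^1(A)$, after one differentiation in it.

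We also use the following standard estimate. If $\alpha$, $T'$ and $1/T'$ are bounded in $C^1$, then for integers $k\ge1$
\begin{equation}\label{E:COMP}
\|\alpha\cdot(u\circ T)\|_{H^k}\le C_k\|u\|_{H^k}+C_k\big(\|\alpha\|_{C^k}+\|T'\|_{C^k}\big)\|u\|_{H^1}.
\end{equation}
The same estimate holds with $C^k$ and $C^1$ in place of $H^k$ and $H^1$.

We use three results of Hamilton~\cite{Ha}. All spaces below are tame Fr\'echet spaces.
\begin{enumerate}
\item[(H1)] (Theorems I.5.3.1 and II.3.1.1) If a smooth tame family of linear maps has a continuous tame family of inverses, then the family of inverses is smooth tame.
\item[(H2)] (Theorem III.1.1.1) Suppose that the derivative of a smooth tame map is invertible at every point of an open set, with a smooth tame family of inverses. Then the map is locally invertible, and its local inverses are smooth tame.
\item[(H3)] (Theorem III.3.3.1) Let $\mathcal H(\mathbf u;\mathbf p)$ be smooth tame, with $\mathcal H(\mathbf u_0;\mathbf p_0)=0$. Suppose that near this point there are smooth tame maps $\mathcal V(\mathbf u;\mathbf p)\mathbf r$, linear in $\mathbf r$, and $\mathcal Q(\mathbf u;\mathbf p)\{\mathbf r',\mathbf r\}$, bilinear in $(\mathbf r',\mathbf r)$, such that
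\[
D_{\mathbf u}\mathcal H\,\mathcal V\mathbf r=\mathbf r+\mathcal Q\{\mathcal H(\mathbf u;\mathbf p),\mathbf r\}.
\]
Then there is a smooth tame map $\mathbf p\mapsto\mathbf u(\mathbf p)$, defined near $\mathbf p_0$, with $\mathcal H(\mathbf u(\mathbf p);\mathbf p)=0$.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016), Art. 4.
\bibitem{BGK} I. B. Bernstein, J. M. Greene, M. D. Kruskal, Exact nonlinear plasma oscillations, Phys. Rev. 108 (1957), 546--550.
\bibitem{BGHP} D. Bian, E. Grenier, W. Huang, B. Pausader, Stability and instability of small BGK waves, arXiv:2601.10030.
\bibitem{BCP} M. Brunetti, F. Califano, F. Pegoraro, Asymptotic evolution of nonlinear Landau damping, Phys. Rev. E 62 (2000), 4109--4114.
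\bibitem{BD} M. Buchanan, J. Dorning, Superposition of nonlinear plasma waves, Phys. Rev. Lett. 70 (1993), 3732--3735.
\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971), 321--340.
\bibitem{De} B. Despr\'es, Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states, Ann. Henri Poincar\'e 20 (2019), 2767--2818.
\bibitem{FRS} E. Faou, F. Rousset, T. Seetohul, Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model, arXiv:2609.16998.
\bibitem{FR} L. Franzoi, E. Roulley, Quasi-periodic traveling electron layers, arXiv:2605.25885.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.
\bibitem{GL} Y. Guo, Z. Lin, The existence of stable BGK waves, Comm. Math. Phys. 352 (2017), 1121--1152.
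\bibitem{GS} Y. Guo, W. Strauss, Instability of periodic BGK equilibria, Comm. Pure Appl. Math. 48 (1995), 861--894.
\bibitem{HM} M. Had\v zi\'c, M. Moreno, On absence of embedded eigenvalues and stability of BGK waves, arXiv:2412.07025.
\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982), 65--222.
\bibitem{Ki} K. Kirchg\"assner, Wave-solutions of reversible systems and applications, J. Differential Equations 45 (1982), 113--127.
\bibitem{La} V. F. Lazutkin, The existence of caustics for a billiard problem in a convex domain, Math. USSR Izv. 7 (1973), 185--214.
\bibitem{Lin} Z. Lin, Instability of periodic BGK waves, Math. Res. Lett. 8 (2001), 521--534.
\bibitem{LZ} Z. Lin, C. Zeng, Small BGK waves and nonlinear Landau damping, Comm. Math. Phys. 306 (2011), 291--331.
\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, KAM theory without action-angle variables, Nonlinearity 18 (2005), 855--895.
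\bibitem{MV} C. Mouhot, C. Villani, On Landau damping, Acta Math. 207 (2011), 29--201.
\bibitem{Po} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, Comm. Pure Appl. Math. 35 (1982), 653--696.
\bibitem{We} R. Weder, Asymptotic stability of Bernstein-Greene-Kruskal (BGK) waves, Landau damping, and scattering theory, arXiv:2606.16194.
\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, Comm. Pure Appl. Math. 28 (1975), 91--140.
\end{thebibliography}

\end{document}
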